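\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\fF}{\mathfrak F}
\newcommand{\bF}{\mathbf F}
\newcommand{\bA}{\mathbf A}
\newcommand{\pq}{\preccurlyeq}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\meas}{meas}

\begin{document}
\title{Sums of eleven ascending powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every sufficiently large integer $n$ has the form
$$n=x_1^2+x_2^3+\cdots+x_{11}^{12}$$
with positive integers $x_1,\ldots,x_{11}$. The best result in the literature requires $13$ variables, and the square-root barrier of the circle method lies at $10$.
\end{abstract}

\maketitle

\section{Introduction}

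Roth's problem on ascending powers asks for the least $s$ such that the equation
\begin{equation}\label{rep}n=x_1^2+x_2^3+\cdots+x_s^{s+1}\end{equation}
is soluble in positive integers for every large $n$. Roth \cite{Roth} showed that $s=50$ is enough. After work of Thanigasalam \cite{Th}, Vaughan \cite{V71} and Br\"udern \cite{Br}, Ford \cite{Ford} reached $s=14$ in 1996, and Liu and Zhao \cite{LZ} reached $s=13$ in 2021. Mermet \cite{Me} has recently shown that their last exponent $14$ can be raised to $17$, still with thirteen variables. We remove two variables.

\begin{theorem}\label{main}
Every sufficiently large integer $n$ can be written as
$$n=x_1^2+x_2^3+\cdots+x_{11}^{12}$$
with positive integers $x_1,\ldots,x_{11}$.
\end{theorem}

Since $\frac12+\frac13+\cdots+\frac1{10}<2$, even square-root cancellation in every Weyl sum would not settle \eqref{rep} for $s\le 9$. Thus $s=10$ is the only case within the square-root barrier that remains open. Our method does not reach it.

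Three ingredients are responsible for the improvement. The first is a form of the efficient differencing of Vaughan \cite{V89} and Wooley \cite{W92,W95} in which the exponential sums are matrices. In the usual method, the diagonal terms limit what a congruence can save. We impose congruences on the rows and on the columns in turn, so that each step lowers the diagonal term of the next. For a Weyl sum $f$ of degree $k$ and length $P$ over products of small primes, this yields
\begin{equation}\label{diag}\int_0^1|f(\alpha)|^{k+1}d\alpha\ll P^{(k+1)/2+\varepsilon}.\end{equation}
The exponent is best possible. For somewhat higher moments we difference twice, and choose the moduli separately on each level set of $f$.

The second ingredient concerns fractions $a/q$ with $q$ near $n^{0.443}$, where our estimates have the least to spare. Liu and Zhao \cite{LZ} treat large denominators by factoring the variable as $x=ly$ with $y^k\approx q^2$, applying the large sieve to $y$, and summing trivially over $l$. See also Br\"udern and Wooley \cite{BW}. We obtain a saving from $l$ as well. By the large sieve for Dirichlet characters, the set of fractions at which a Weyl sum is large must expand under multiplication by $l^k$.

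The third ingredient is a sharper version of the unbalanced form of Davenport's method \cite{Dav} that was introduced in \cite[Section 4]{LZ}.

The plan of splitting the variables into two groups, one of them shortened and attached to the cube, is taken from \cite{LZ}. Level sets of smooth Weyl sums are also central to the linear bounds in Waring's problem of Chow and Dietmann \cite{CD} and Davidson \cite{D}, which concern higher moments than ours. The thought of working with two moduli at once was prompted by the two-modulus estimate of Wooley announced in \cite{DW}. That paper also separates primes by a random colouring, as we do. We use no result of \cite{CD,D,DW}.

We write $e(z)=e^{2\pi iz}$. Throughout, $\eta>0$ is a small constant, $n$ is large in terms of $\eta$, and $R=n^{\eta}$. Constants implied by $\ll$ and $O$ may depend on $\eta$. We write $A\pq B$ if for each $\varepsilon>0$ one has $A\ll_\varepsilon n^{\varepsilon}B$ whenever $\eta$ is small enough in terms of $\varepsilon$. Thus $R^C\pq1$ when $C$ is independent of $\eta$. Inductions whose length depends on $\eta$ will only use $\ll$.

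\section{Outline of the proof}

A \emph{system of length $r$} is a sequence $\cP_1,\ldots,\cP_r$ of pairwise disjoint, possibly empty, sets of primes in $(R/2,R]$. For $S\subseteq\{1,\ldots,r\}$, let $\cP_S$ be the set of products $\prod_{i\in S}p_i$ with $p_i\in\cP_i$. The \emph{sum of degree $k$} attached to the system is
\begin{equation}\label{deff}f(\alpha)=\sum_{p_1\in\cP_1}\cdots\sum_{p_r\in\cP_r}e\big((p_1\cdots p_r)^k\alpha\big).\end{equation}
We put $P=R^r$. A pair $(u,\xi)$ with $u\ge2$ and $\xi\ge0$ is \emph{permissible for $k$} if
$$\int_0^1|f(\alpha)|^u d\alpha\pq P^{u/2+\xi}$$
uniformly over all systems with $P\le n$. Decreasing $u$ or increasing $\xi$ preserves this property.

Let
$$\lambda=0.894,\qquad K_1=\{7,8,9,11,12\},\qquad K_2=\{4,5,6,10\}.$$
Put $r_k=\lfloor\lambda/(k\eta)\rfloor$ for $k\in K_1$, put $r_k=\lfloor1/(k\eta)\rfloor-1$ for $k\in K_2$, and let $P_k=R^{r_k}$. Then $P_k^k\le nR^{-2}$. Divide $(R/2,R]$ into $r_k$ intervals of equal length. The primes in these intervals form a system, and we denote its sum of degree $k$ by $f_k$. Note that $f_k(0)\asymp P_k(\log n)^{-r_k}$. We define
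$$F=\prod_{k\in K_1}f_k,\qquad G=\prod_{k\in K_2}f_k,$$
$$\sigma_1=\sum_{k\in K_1}\frac1k=0.5532106\ldots,\qquad \sigma_2=\sum_{k\in K_2}\frac1k=\frac{43}{60}.$$
Fix a smooth function $w\ge0$, supported in $[1/4,2]$ and equal to $1$ on $[1/2,1]$. With $X=n^{1/3}$, let
$$F_2(\alpha)=\sum_x w(x/\sqrt n)e(x^2\alpha),\qquad F_3(\alpha)=\sum_{X/4<x\le X/2}e(x^3\alpha),$$
and put $\mathcal F=F_2F_3FG$. Theorem \ref{main} will follow from
\begin{equation}\label{goal}\mathcal N(n):=\int_0^1\mathcal F(\alpha)e(-n\alpha)d\alpha\gg\mathcal F(0)n^{-1}.\end{equation}

We need two complete mean values, which are proved in Sections 4 and 5.

\begin{lemma}\label{meanG}One has $\displaystyle\int_0^1|G(\alpha)|^2d\alpha\pq G(0)^2n^{-0.684}$.\end{lemma}

\begin{lemma}\label{meanF}One has $\displaystyle\int_0^1|F_3(\alpha)F(\alpha)|^2d\alpha\pq F_3(0)^2F(0)^2n^{-0.8279}$.\end{lemma}

As $0.684+0.8279>3/2$, these allow us to replace $F_2$ by its major arc approximation on the whole circle. What remains is a sum over Farey fractions. Let $\fF=\fF(Q)$ be the set of reduced fractions $a/q$ modulo $1$ with $Q<q\le2Q$. Whenever $\fF$ occurs, we assume that
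\begin{equation}\label{range}Q^2=n^{\omega},\qquad 0.05\le\omega\le1,\qquad |\beta|\le R/n.\end{equation}

\begin{lemma}\label{farey1}One has
$$\sum_{\alpha\in\fF}|G(\alpha+\beta)|^2\pq G(0)^2n^{0.3157\omega}.$$
If $\omega\le\lambda$, then also
$$\sum_{\alpha\in\fF}|F(\alpha+\beta)|^2\pq F(0)^2n^{0.4468\omega}.$$
\end{lemma}

This is proved in Section 6. It is too weak for $\omega$ near $0.886$, and there we use the following estimate from Section 7.

\begin{lemma}\label{farey2}If $\omega\ge0.874$, then
$$\sum_{\alpha\in\fF}|G(\alpha+\beta)|^2\pq G(0)^2n^{0.439\omega-0.119}.$$
\end{lemma}

In Section 8 we combine these lemmas as follows.

\begin{lemma}\label{farey3}One has
$$\sum_{\alpha\in\fF}|(F_3FG)(\alpha+\beta)|\pq F_3(0)F(0)G(0)\,Q^{1/2}n^{-0.0001}.$$
\end{lemma}

This disposes of all denominators above $n^{1/40}$. The smaller ones are handled by standard arguments.

\section{Efficient differencing with matrices}

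In this section we prove \eqref{diag}.

\begin{lemma}\label{diagonal}For $k\ge3$, the pair $(k+1,0)$ is permissible for $k$.\end{lemma}

Put $u=k+1$. A \emph{configuration of type $(r,a,b)$} is a system
$$\cP_1,\ldots,\cP_r,\quad \mathcal Q_1,\ldots,\mathcal Q_a,\quad \mathcal Q_1',\ldots,\mathcal Q_b'.$$
Let $x$, $m$ and $m'$ run over the products of one prime from each $\cP_i$, from each $\mathcal Q_i$ and from each $\mathcal Q_i'$, respectively. We call the rational numbers $\rho=(x/mm')^k$ the \emph{frequencies}. They are distinct.

Let $\Gamma$ be the subgroup of $\mathbb Q/\Z$ generated by the numbers $p^{-k}$ with $p\in\bigcup\mathcal Q_i$, and define $\Gamma'$ likewise from the $\mathcal Q'_i$. Each frequency is congruent modulo $1$ to $\gamma+\gamma'$ for exactly one $(\gamma,\gamma')\in\Gamma\times\Gamma'$. Let $\bF(\alpha)$ be the $\Gamma\times\Gamma'$ matrix with entries
$$\bF(\alpha)_{\gamma,\gamma'}=\sum_{\rho\equiv\gamma+\gamma'\ (\mathrm{mod}\ 1)}e(\rho\alpha).$$
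For $t\in\Z$ we have
\begin{equation}\label{period}\bF(\alpha+t)=D_t\bF(\alpha)D_t',\end{equation}
where $D_t$ and $D_t'$ are the diagonal matrices with entries $e(t\gamma)$ and $e(t\gamma')$. For matrix-valued functions we use the norms
$$\|\bF\|_s=\Big(\int_0^1\tr\big((\bF\bF^*)^{s/2}\big)d\alpha\Big)^{1/s}\qquad(s\ge1),$$
which satisfy the inequalities of Minkowski and H\"older. Let $N(r,a,b)$ be the maximum of $\|\bF\|_u$ over configurations of type $(r,a,b)$. Transposition gives $N(r,a,b)=N(r,b,a)$. When $a=b=0$, the matrix $\bF$ is the scalar \eqref{deff}.

\begin{lemma}\label{recursion}For $r\ge1$ one has
$$N(r,a,b)^u\ll R^{u/2}N(r-1,a,b)^u+R^{u-3}N(r,a,b+1)^2N(r-1,a,b)^{u-2}.$$
\end{lemma}

\begin{proof}
Write $N=N(r,a,b)$, $N_-=N(r-1,a,b)$ and $N_+=N(r,a,b+1)$, and take $\bF$ with $\|\bF\|_u=N$. For $p\in\cP_r$, let $\bF_p$ be the part of $\bF$ with $p\mid x$. Then
$$\bF_p(\alpha)=U_p\mathbf G(p^k\alpha)(U_p')^*,$$
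where $\mathbf G$ belongs to the configuration with $\cP_r$ deleted, and $U_p,U_p'$ are the permutation matrices of multiplication by $p^k$ on $\Gamma,\Gamma'$. In particular $\|\bF_p\|_u\le N_-$.

Place each prime of $\cP_r$ in $\cP'$ or in $\cP''$, independently and with equal probability. Let $\bA=\sum_{p\in\cP'}\bF_p$ and $\mathbf B=\sum_{p\in\cP''}\bF_p$. Then
$$\bF^*\bF=\sum_p\bF_p^*\bF_p+4\,\mathbb E\,\bA^*\mathbf B,$$
so for some partition we have
\begin{equation}\label{split}N^2\le RN_-^2+4\|\bA^*\mathbf B\|_{u/2}.\end{equation}

Fix $p\in\cP''$, and put $A=(\bA\bA^*)^{1/2}$ and $B=(\bF_p\bF_p^*)^{1/2}$. The squares of the non-zero singular values of $\bA^*\bF_p$ are the non-zero eigenvalues of $BA^2B$. The Araki--Lieb--Thirring inequality \cite{Ar} states that $\tr\big((BCB)^s\big)\le\tr(B^sC^sB^s)$ for $s\ge1$ and positive semidefinite $B,C$. Hence, with $\vartheta=u/(2u-4)\le1$,
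$$\tr\big((BA^2B)^{u/4}\big)\le\tr(A^{u/2}B^{u/2})\le\big(\tr(A^2B^{u-2})\big)^{\vartheta}\big(\tr A^u\big)^{1-\vartheta}.$$
The last step is the ordinary H\"older inequality. Indeed, if $A$ and $B$ have eigenvalues $a_i,b_j$ and orthonormal eigenvectors $y_i,z_j$, then $\tr(A^sB^t)=\sum|\langle y_i,z_j\rangle|^2a_i^sb_j^t$. Let
$$X_p=\int_0^1\tr\big(\bA\bA^*(\bF_p\bF_p^*)^{u/2-1}\big)d\alpha.$$
Since $\|\bA\|_u\le N$, we obtain
\begin{equation}\label{cross}
\|\bA^*\mathbf B\|_{u/2}^{u/2}\le R^{u/2-1}\sum_{p\in\cP''}X_p^{\vartheta}N^{u(1-\vartheta)}
\le R^{u/2-\vartheta}\Big(\sum_{p\in\cP''}X_p\Big)^{\vartheta}N^{u(1-\vartheta)}.
\end{equation}

We now difference. The $(\gamma,\gamma')$ entry of $U_p^*\bA(\theta/p^k)U_p'$ is the sum of $e(\rho\theta/p^k)$ over those frequencies $\rho$ of $\bA$ for which
$$\rho/p^k\equiv\gamma+\gamma'+\zeta\pmod1$$
with some $\zeta\in p^{-k}\Z/\Z$. Here $\zeta\ne0$, because $p\nmid x$. Write this matrix accordingly as $\sum_\zeta\bA_{p,\zeta}(\theta)$. For $t\in\Z$,
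$$\bA_{p,\zeta}(\theta+t)=e(t\zeta)D_t\bA_{p,\zeta}(\theta)D_t'.$$
Substitute $\alpha=(\theta+t)/p^k$ in $X_p$, use \eqref{period} for $\mathbf G$, and average over $0\le t<p^k$. Products of terms with different $\zeta$ cancel, and so
$$X_p=\int_0^1\tr\Big(\sum_\zeta\bA_{p,\zeta}\bA_{p,\zeta}^*\,(\mathbf G\mathbf G^*)^{u/2-1}\Big)d\theta.$$
Let $\bF^+$ belong to the configuration in which $\cP_r$ is replaced by $\cP'$ and $\mathcal Q'_{b+1}=\cP''$ is adjoined. Apart from zero columns, $\bF^+$ consists of the matrices $\bA_{p,\zeta}$ placed side by side. Therefore
$$\sum_{p\in\cP''}X_p=\int_0^1\tr\big(\bF^+(\bF^+)^*(\mathbf G\mathbf G^*)^{u/2-1}\big)d\theta\le N_+^2N_-^{u-2}.$$
As $u/(2\vartheta)-1=u-3$, the lemma follows from \eqref{split} and \eqref{cross}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{diagonal}]
Put $\Delta=2r-(k-1)(a+b)$. We claim that if $|a-b|\le1$, $\Delta\ge0$ and $R^r\le n$, then
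\begin{equation}\label{claim}N(r,a,b)\ll R^{k+1}\cdot R^{r/2-(k-3)(a+b)/4}.\end{equation}
The case $a=b=0$ is the lemma.

Suppose first that $\Delta<k-1$. We show that each row of $\bF$ involves $O(R^{k+1})$ frequencies. If $r<k$, then $a+b\le2$ and this is trivial. Let $r\ge k$. The row determines $m$ and the class of $(x/m')^k$ modulo $m^k$. So it determines the class of $x/m'$ modulo $m^k$ up to $k^a$ choices. Fix this class and the first $k$ prime factors of $x$, and let $x_1$ be the remaining factor of $x$. Since
$$r+b-ka=\tfrac12\Delta+\tfrac12(k+1)(b-a)<k,$$
two solutions $(x_1,m')$ and $(\tilde x_1,\tilde m')$ give products $x_1\tilde m'$ and $\tilde x_1m'$ that are at most $R^{ka-1}<m^k$. These products are congruent modulo $m^k$, so they are equal and the solutions coincide.

The same bound holds for columns. By Schur's test, $\bF(\alpha)$ has operator norm $O(R^{k+1})$. Moreover $\|\bF\|_2^2\le R^{r+a+b}$ by orthogonality. Thus $\|\bF\|_u^u\ll R^{(k+1)u+r+a+b}$. This implies \eqref{claim}, because
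$$u\Big(\frac r2-\frac{(k-3)(a+b)}4\Big)=r+a+b+\frac{(k-1)\Delta}4.$$

For $\Delta\ge k-1$ we use induction on $\Delta$. By symmetry we may assume that $b\le a$. Then \eqref{claim} is known for $(r-1,a,b)$ and for $(r,a,b+1)$. Since $u-3-\frac12(k-3)-\frac12(u-2)=0$, Lemma \ref{recursion} gives it for $(r,a,b)$.
\end{proof}

\section{Efficient differencing on level sets}

We now pass to higher moments.

\begin{lemma}\label{higher}Let $k\ge4$ and $2\le t\le2k$, and suppose that $(t,0)$ is permissible for $k$. Then the following pairs are permissible for $k$:
\begin{enumerate}
\item[(i)] $\big(2+\frac{10t}{t+10},\,0\big)$, provided that $k=4$;
\item[(ii)] $\big(t+2,\,\frac{t(2k+t)}{8k^2}\big)$;
\item[(iii)] $\big(t+2-\frac{t^2}{2E},\,\frac kE\big)$ with $E=k+1+\frac t2+\frac{4k^2}t$, provided that $k\le6$ and $t(t-2)\ge4(k+1)$.
\end{enumerate}
\end{lemma}

The first step is to separate the variable that is differenced from the variables that supply the moduli.

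\begin{lemma}\label{separate}Let $u\ge2$ and $\xi\ge0$. Suppose that whenever $f$ and $g$ are the sums of degree $k$ of two systems of the same length with no prime in common, and $P\le n$, the set
$$\mathcal A=\{\alpha\in[0,1]:\ \min(|f(\alpha)|,|g(\alpha)|)\ge P^{1/2+v}\}$$
satisfies $\meas\mathcal A\pq P^{\xi-uv}$, uniformly for $0\le v\le1/2$. Then $(u,\xi)$ is permissible for $k$.
\end{lemma}

\begin{proof}
Let $U(r)$ be the maximum of $\|f\|_u$ over systems of length $r$. Let $W(r)$ be the maximum of $\|\min(|f|,|g|)\|_u$ over pairs as above. A dyadic dissection gives $W(r)\pq R^{r(1/2+\xi/u)}$.

Let $f^{(d)}$ be the part of \eqref{deff} with $d\mid p_1\cdots p_r$. Colour the primes at random with two colours, and let $f'$ and $f''$ be the parts of $f$ that use only the first and only the second colour. Then
$$\sum_S(-1)^{|S|}\sum_{d\in\cP_S}|f^{(d)}|^2=4^r\,\mathbb E\,f'\overline{f''},$$
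since both sides are the sum of $e((x^k-y^k)\alpha)$ over coprime pairs. We have $\|f^{(d)}\|_u\le U(r-|S|)$ and $\|f'f''\|_{u/2}\le2U(r)W(r)$. Isolating the term $S=\emptyset$, we find that
$$U(r)\ll W(r)+\max_{1\le s\le r}R^{s/2}U(r-s).$$
By induction $U(r)\ll\max_{0\le s\le r}R^{s/2}W(r-s)$, which suffices.
\end{proof}

\begin{proof}[Proof of Lemma \ref{higher}]
Let $f,g,v,\mathcal A$ be as in Lemma \ref{separate}, and put $V=P^{1/2+v}$. Let $\mathcal X$ be the set of integers over which $f$ is summed. We shall find values $\theta\in[0,1/2]$ for which
\begin{equation}\label{level}\meas\mathcal A\pq P^{-(t+2)v+t\theta/2}.\end{equation}

\emph{The first difference.} Let $M=R^{\lfloor\theta r\rfloor}$ and $H=PM^{-k}$. Write $g(\alpha)=\sum_m g_1(m^k\alpha)$, where $m\le M$ is the product of the first $\lfloor\theta r\rfloor$ primes. Let $w_1=M|g_1|/V$ where this is at least $1/2$, and let $w_1=0$ elsewhere. Then
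$$1_{\mathcal A}(\alpha)\le\frac2M\sum_m w_1(m^k\alpha),\qquad \int_0^1(w_1+w_1^2)\,d\alpha\pq\Delta:=P^{-tv}M^{t/2}.$$
The elements of $\mathcal X$ are coprime to $m$, so each value of $x^k$ modulo $m^k$ arises from $O(1)$ classes of $x$. By orthogonality and Cauchy's inequality,
$$\int_0^1|f(\alpha)|^2w_1(m^k\alpha)d\alpha\ll\int_0^1\sum_{\substack{x,y\in\mathcal X\\x\equiv y\ (\mathrm{mod}\ m^k)}}e\Big(\frac{x^k-y^k}{m^k}\alpha\Big)w_1(\alpha)d\alpha.$$
For $1\le h\ll H$, put $\Psi(y)=\Psi_{h,m}(y)=m^{-k}\big((y+hm^k)^k-y^k\big)$ and
$$f_{h,m}(\alpha)=\sum_{y,\;y+hm^k\in\mathcal X}e(\Psi(y)\alpha),\qquad \Phi_1=\sum_{h,m}f_{h,m}.$$
It follows that
$$V^2\meas\mathcal A\pq P\Delta+M^{-1}I,\qquad I=\int_0^1|\Phi_1|w_1\,d\alpha.$$
Hence \eqref{level} holds as soon as $I\pq MP\Delta$.

Let $k=4$. Then $\Psi(y)=h(x+y)(x^2+y^2)$ with $x=y+hm^4$. By the divisor bound, each value of this expression arises from $\pq1$ triples $(y,h,m)$. So $I^2\pq PHM\Delta$, which is enough if $\Delta M^5\succcurlyeq1$. We may therefore take $\theta=2tv/(t+10)$, and (i) follows.

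\emph{The second difference.} Suppose now that
$$\phi:=(4k\theta-2)/t\in[0,1/k],$$
and let $L=R^{\lfloor\phi r\rfloor}$. Write $g_1(\alpha)=\sum_l g_2(l^k\alpha)$, where $l\le L$ is the product of the next $\lfloor\phi r\rfloor$ primes. Let $w_2=ML|g_2|/V$ where this is at least $1/4$, and let $w_2=0$ elsewhere. Then
$$w_1(\alpha)\le\frac2L\sum_l w_2(l^k\alpha),\qquad \int_0^1(w_2+w_2^2)\,d\alpha\pq\Delta L^{t/2}\pq\Delta':=\Delta PH^{-2}.$$
Cauchy's inequality and orthogonality give
$$I^2\pq\Delta HM\int_0^1\sum_{h,m}|f_{h,m}|^2w_1\,d\alpha\pq\Delta HM\Big(HMP\Delta'+\frac1L\int_0^1|\Phi_2|w_2\,d\alpha\Big),$$
where
$$\Phi_2(\alpha)=\sum_{h,m,l}\ \sum_{\substack{y\ne y'\\ l^k\mid\Psi(y)-\Psi(y')}}e\Big(\frac{\Psi(y)-\Psi(y')}{l^k}\alpha\Big)$$
and $y,y'$ range as in $f_{h,m}$. The first term contributes $(MP\Delta)^2$. So \eqref{level} holds provided that
\begin{equation}\label{need}\int_0^1|\Phi_2|w_2\,d\alpha\pq HMLP\Delta'.\end{equation}

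We claim that
\begin{equation}\label{terms}\Phi_2(0)\pq HMLP^2L^{-k}.\end{equation}
Let $p\mid l$ and $a=hm^k$. Then $\Psi=h\Xi$, where $\Xi(y)=((y+a)^k-y^k)/a$. We count the pairs of units $y,y'$ modulo $p^k$ with $\Psi(y)\equiv\Psi(y')$.

If $p\mid h$, then $\Xi'(y)\equiv k(k-1)y^{k-2}\not\equiv0\pmod p$, and Hensel's lemma gives $O(p^k(h,p^k))$ pairs. If $p\nmid h$, then $\Xi'$ and $\Xi''$ have no common zero modulo $p$. Indeed, such a zero would give $ay^{k-2}\equiv0$, hence $y\equiv0$, and then $a\equiv0$. Consequently
$$\sum_{y\bmod p^i}e(c\,\Xi(y)/p^i)\ll p^{i/2}\qquad(p\nmid c),$$
by Weil's bound when $i=1$ and by stationary phase \cite[Section 12.3]{IK} when $i\ge2$. Orthogonality now gives $O(p^k)$ pairs. Since $l^k\le P$ and $\sum_{h\ll H}(h,l^k)\ll H$, the claim follows.

If $\phi=1/k$, that is $\theta=(2k+t)/(4k^2)$, then \eqref{terms} implies \eqref{need}. This proves (ii).

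For (iii), put $b=y-y'$ and $z=y+y'+a$. Then $2^k(\Psi(y)-\Psi(y'))=hb\,\Xi_k$, where
\begin{gather*}
\Xi_4=16(3z^2+a^2+b^2),\qquad \Xi_5=80z(z^2+a^2+b^2),\\
\Xi_6=8\big(15z^4+30z^2(a^2+b^2)+3a^4+10a^2b^2+3b^4\big).
\end{gather*}
Given $l$ and a frequency of $\Phi_2$, there are $\pq1$ choices for $h$, $b$ and $\Xi_k$. There are then $\pq1$ choices for $z$ and $a$. For $k=5$ this is the divisor bound. For $k=4$ and $k=6$ it follows from the fact that an equation $AY^2+BZ^2=C$ with $ABC\ne0$ has $O((|ABC|T)^\varepsilon)$ solutions with $1\le Y,Z\le T$ (see \cite[Lemma 3.5]{VW}), together with the identity
$$\tfrac38\Xi_6+11b^4=45(z^2+a^2+b^2)^2-(6a^2+5b^2)^2.$$
Thus $\int_0^1|\Phi_2|^2d\alpha\pq L\Phi_2(0)$. By Cauchy's inequality and \eqref{terms}, we obtain \eqref{need} when $\Delta'HML^k\succcurlyeq1$. This is the case if
\begin{equation}\label{choice}tv=(k+1+t/2)\theta+k\phi,\end{equation}
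that is, if $\theta=(tv+2k/t)/E$. For this $\theta$, the bound \eqref{level} is exactly what (iii) requires.

It remains to check \eqref{level} for this $\theta$ when $\phi\notin[0,1/k]$. If $\phi>1/k$, we have already proved it with a smaller $\theta$. If $\phi<0$, then \eqref{choice} and $t(t-2)\ge4(k+1)$ give $4v\le t\theta$. In that case \eqref{level} follows from $\meas\mathcal A\pq P^{-tv}$.
\end{proof}

Let $k=4$ and iterate (i), starting from $t=5$. The exponents increase to $1+\sqrt{21}$, and the trivial bound $|f|\le P$ shows that $(1+\sqrt{21},0)$ is permissible as well. This value satisfies $t(t-2)=20$, so we may insert it in (iii). For $k\ge5$ we take $t=k+1$ in (ii) and (iii). The outcome is as follows.

\begin{lemma}\label{table}For $k\ge4$, the pairs $(k+1,0)$ and $\big(k+3,\frac{(k+1)(3k+1)}{8k^2}\big)$ are permissible for $k$. So are the pairs $(u,\xi)$ in the table
$$\begin{array}{c|ccccc}
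k&4&4&5&6&10\\ \hline
u&5.582&6.773&7.298&8.211&13\\
\xi&0&0.2078&0.1949&0.1932&0.4263
\end{array}$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{meanG}]
Attach the weights $b=1.054,\ 0.946,\ 2,\ 2,\ 2$ to the five columns of the table, so that $|G|^2=\prod|f_k|^b$. Summing over the columns, we find that
\begin{equation}\label{weights}\sum\frac bu<1,\qquad \sum\frac{b\,\xi}{ku}<0.03235,\qquad \sum\frac b{ku}>0.192.\end{equation}
By H\"older's inequality, $\int_0^1|G|^2d\alpha\pq n^{\sigma_2+0.03235}$. Finally, $\sigma_2-0.03235>0.684$.
\end{proof}

\section{A refinement of Davenport's method}

As in \cite[Lemma 4.2]{LZ}, we move both copies of one variable to the same side of the equation. We then remove the diagonal before applying Cauchy's inequality. In this way the higher moment $\|Ff_9\|_2$ is kept out of the diagonal term.

\begin{lemma}\label{davenport}Let $H=n^{\lambda-2/3}$. Then
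$$\|F_3F\|_2^2\pq\big(X+Hf_9(0)\big)\|F\|_2^2+H^{1/2}\|Ff_9\|_2\,\frac{F(0)}{f_9(0)}.$$
\end{lemma}

\begin{proof}
Write $f_7f_8f_{11}f_{12}=\sum_a r(a)e(a\alpha)$, and dissect dyadically according to the size of $r(a)$. For some $\Lambda\ge1$ we obtain $\|F_3F\|_2^2\pq\Lambda^2T$, where $T$ counts the solutions of
$$x_1^3-x_2^3+a_1=a_2+z_1^9-z_2^9.$$
Here $x_1,x_2$ range as in $F_3$, and $z_1,z_2$ range as in $f_9$, while $a_1,a_2$ lie in
$$\mathcal B=\{a:\ \Lambda\le r(a)<2\Lambda\}.$$
The solutions with $x_1=x_2$ contribute at most $X\|F\|_2^2$ to $\Lambda^2T$. By symmetry, it remains to bound the number $T_1$ of solutions with $h=x_1-x_2>0$. In these solutions $h\ll H$.

Let $\nu(b)$ be the number of ways to write $b=a_2+z_1^9-z_2^9$. Let $\rho_h(b)$ be the number of ways to write $b=(x+h)^3-x^3+a$ with $X/4<x\le X/2$ and $a\in\mathcal B$. Then $T_1\le\sum_{h,b}\nu(b)\rho_h(b)$. The sum $\sum_{h,b}\rho_h(b)(\rho_h(b)-1)$ counts solutions of
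$$3h(x-x')(x+x'+h)=a'-a\ne0,$$
and is therefore $\pq|\mathcal B|^2$. Every integer $\rho\ge0$ satisfies $\rho\le1+\sqrt{\rho(\rho-1)}$. Hence
$$T_1\pq H\sum_b\nu(b)+|\mathcal B|\Big(H\sum_b\nu(b)^2\Big)^{1/2}.$$
To finish, observe that $\Lambda|\mathcal B|\le F(0)/f_9(0)$ and
$$\Lambda^2\sum_b\nu(b)=\Lambda^2|\mathcal B|f_9(0)^2\le f_9(0)\|F\|_2^2,\qquad \Lambda^2\sum_b\nu(b)^2\le\|Ff_9\|_2^2.$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{meanF}]
Since $\sum_{k\in K_1}2/(k+1)=0.9927\ldots<1$, H\"older's inequality and Lemma \ref{diagonal} give $\|F\|_2^2\pq n^{\lambda\sigma_1}$. When $k$ runs through $7,8,9,9,11,12$, we have
$$\sum\frac2{k+3}=0.9913\ldots,\qquad \sum\frac2{k+3}\cdot\frac{(k+1)(3k+1)}{8k^3}=0.04893\ldots.$$
So Lemma \ref{table} gives $\|Ff_9\|_2^2\pq n^{\lambda(\sigma_1+1/9+0.049)}$. Now
$$\tfrac{10}9\lambda<1\qquad\text{and}\qquad\lambda\big(1+\sigma_1-\tfrac19+0.049\big)=1.33304\ldots<\tfrac43.$$
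Lemma \ref{davenport} therefore yields $\|F_3F\|_2^2\pq n^{1/3+\lambda\sigma_1}$, and $\frac13+\lambda\sigma_1>0.8279$.
\end{proof}

\section{Large sieve inequalities}

We use two forms of the large sieve. If $g$ is a trigonometric polynomial of degree at most $N$, where $N\ge1$, and $\alpha$ runs over points that are $\delta$-spaced modulo $1$, then for $u\ge1$
\begin{equation}\label{addsieve}\sum_\alpha\ \sup_{|\theta|\le1/N}|g(\alpha+\theta)|^u\ll(N+\delta^{-1})\int_0^1|g(\theta)|^ud\theta.\end{equation}
To see this, write $g$ as its convolution with a de la Vall\'ee Poussin kernel, which is $O(N(1+N\|\theta\|)^{-2})$, and apply H\"older's inequality. The second form is \cite[Theorem 7.13]{IK}:
\begin{equation}\label{multsieve}\sum_{d\le D}\ \sum_{\substack{\chi\bmod d\\ \chi\text{ primitive}}}\Big|\sum_{m\le N}c_m\chi(m)\Big|^2\ll(N+D^2)\sum_{m\le N}|c_m|^2.\end{equation}

Assume \eqref{range}. In this section $f=f_k$, $r=r_k$ and $P=P_k$, and we suppose that $\omega\le\lambda$ if $k\in K_1$. Let $(u,\xi)$ be permissible for $k$, with $u\ge5$. Take the least $j\ge0$ with $R^{k(r-j)}\le Q^2$, and put
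$$L=R^j,\qquad Y=P/L.$$
Then $Y^k\le Q^2\pq Y^k$. For $S\subseteq\{1,\ldots,r\}$ and $\alpha=a/q\in\fF$, let $f_S(\alpha)$ be the part of $f(\alpha+\beta)$ in which $p_i\mid q$ exactly for $i\in S$. Thus $f(\alpha+\beta)=\sum_Sf_S(\alpha)$. Note that $q$ has only $O(1)$ prime factors in $(R/2,R]$.

\begin{lemma}\label{rescale}One has
$$\sum_{\alpha\in\fF}|f_S(\alpha)|^u\pq Q^2L^uY^{u/2+\xi}R^{-3|S|/2}.$$
\end{lemma}

\begin{proof}
If $|S|>r-j$, then $R^{|S|}>Y$, and the trivial bound $f_S\ll PR^{-|S|}$ gives
\begin{equation}\label{bigS}\sum_{\alpha\in\fF}|f_S(\alpha)|^u\ll Q^2L^uY^{3/2}R^{-3|S|/2}.\end{equation}
Otherwise, choose a set $J$ of $j$ indices outside $S$. Let $T$ run over the sets of indices that contain $S$ and are disjoint from $J$. Write $g_T$ for the sum of degree $k$ formed from the indices outside $T\cup J$. Its frequencies are at most $N_T=(YR^{-|T|})^k$. Put
$$g_T^*(\alpha)=\sup_{|\theta|\le1/N_T}|g_T(\alpha+\theta)|,\qquad \psi(a/q)=\sum_T\sum_{\substack{d\in\cP_T\\d\mid q}}g_T^*(d^ka/q).$$
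For $i\notin S\cup J$, write $1_{p_i\nmid q}=1-1_{p_i\mid q}$. Since $|\beta|P^k\le1$, this shows that
\begin{equation}\label{major}|f_S(a/q)|\le\sum_{\substack{l\in\cP_J\\(l,q)=1}}\psi(l^ka/q).\end{equation}

Fix $T$, $d$ and $b=(q,d^k)$. The fraction $d^ka/q$ has reduced denominator $q/b$, and it takes each value modulo $1$ at most $b$ times. By \eqref{addsieve}, the corresponding terms $g_T^*(d^ka/q)^u$ add up to
$$\ll b\,(Q^2b^{-2}+N_T)\int_0^1|g_T|^ud\alpha\pq Q^2(YR^{-|T|})^{u/2+\xi},$$
because $bN_T\le Y^k$. There are at most $R^{|T|}$ values of $d$, and $O(1)$ values of $b$ for each. As $\psi(a/q)$ has $O(1)$ terms and $u\ge5$, we get
\begin{equation}\label{psi}\sum_{\alpha\in\fF}\psi(\alpha)^u\pq Q^2Y^{u/2+\xi}R^{-3|S|/2}.\end{equation}
Multiplication by $l^k$ permutes the reduced fractions with denominator $q$. So the lemma follows from \eqref{major} by H\"older's inequality.
\end{proof}

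\begin{proof}[Proof of Lemma \ref{farey1}]
Summing over $S$, we obtain
$$\frac1{|\fF|}\sum_{\alpha\in\fF}|f_k(\alpha+\beta)|^u\pq f_k(0)^un^{\omega(\xi-u/2)/k}.$$
Apply H\"older's inequality, with the weights \eqref{weights} for $G$ and with $u=k+1$ for $F$. It remains to note that $1-\sigma_2+0.03235<0.3157$ and $1-\sigma_1<0.4468$.
\end{proof}

The next lemma gains from the sum over $l$ in \eqref{major}. For $\cE\subseteq\fF$, let $\cE_q$ be the set of reduced residues $a$ modulo $q$ with $a/q\in\cE$.

\begin{lemma}\label{gain}Suppose that $L\le Y$, $L\le D_0^2$ and $0\le\kappa\le1/2$. Let $\cE\subseteq\fF$ be non-empty. Suppose that for all $q$ and all $d\mid q$ with $d\le D_0$, each residue class modulo $d$ contains $\pq\delta q/d$ elements of $\cE_q$, where
\begin{equation}\label{hyp}\delta\pq L^{-\kappa}\qquad\text{and}\qquad Q^2\delta^2\pq D_0^{1-2\kappa}|\cE|.\end{equation}
If $|f_S|\ge V$ on $\cE$, then
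$$|\cE|V^u\pq Q^2L^{u-\kappa}Y^{u/2+\xi}R^{-3|S|/2}.$$
\end{lemma}

\begin{proof}
For $|S|>r-j$ this follows from \eqref{bigS}. Otherwise we keep the notation of Lemma \ref{rescale}, and define
$$\nu(a/q)=L^{-1}\,\#\{(l,a')\in\cP_J\times\cE_q:\ l^ka'\equiv a\ (\mathrm{mod}\ q)\}\qquad(a/q\in\fF).$$
Then $\sum\nu\le|\cE|$. By \eqref{major} and H\"older's inequality,
$$V|\cE|\le L\sum_{\fF}\psi\nu\le L\Big(\sum_{\fF}\psi^u\Big)^{1/u}\Big(\sum_{\fF}\nu^2\Big)^{1/u}|\cE|^{1-2/u}.$$
In view of \eqref{psi}, it is enough to prove that $\sum\nu^2\pq L^{-\kappa}|\cE|$.

For a character $\chi$ modulo $q$, let
$$W(\chi)=\frac1{\varphi(q)}\Big|\sum_{a\in\cE_q}\chi(a)\Big|^2.$$
We have $W(\chi)\pq Q\delta^2$ by the hypothesis with $d=1$. By orthogonality, $\sum_{q,\chi}W(\chi)=|\cE|$ and
\begin{equation}\label{parseval}\sum_{\fF}\nu^2=\sum_{Q<q\le2Q}\ \sum_{\chi\bmod q}W(\chi)\prod_{i\in J}\Big|\frac1R\sum_{p\in\cP_i}\chi^k(p)\Big|^2.\end{equation}
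Let $\chi^*$ be the primitive character that induces $\chi^k$, and let $d$ be its conductor. We shall use the fact that the $k$-th power map on $(\Z/q\Z)^\times$, and on its dual, has a kernel of size $\pq1$.

First let $d\le D_0$. Then $\chi$ is trivial on the group $\mathcal H$ of $k$-th powers of the units congruent to $1$ modulo $d$, and $q/d\pq|\mathcal H|$. The sum of $W(\chi)$ over all $\chi$ that are trivial on $\mathcal H$ equals
$$|\mathcal H|^{-1}\#\{(a,a')\in\cE_q^2:\ a/a'\in\mathcal H\}\pq\delta|\cE_q|.$$
Summing over $d$ and $q$, we see that these characters contribute $\pq\delta|\cE|\pq L^{-\kappa}|\cE|$ to \eqref{parseval}.

Next let $D<d\le2D$, where $D_0\le D\le2Q$. Put
$$\pi(\chi^*)=\frac1R\Big(1+\max_i\Big|\sum_{p\in\cP_i}\chi^*(p)\Big|\Big).$$
The product in \eqref{parseval} is $O(\pi(\chi^*)^{2j})$. Let $s$ be the least positive integer with $R^s\ge D^2$. Then $s\ge j$, and \eqref{multsieve}, applied to the $s$-th powers of the sums over primes, gives $\sum_{\chi^*}\pi(\chi^*)^{2s}\ll1$. Each $\chi^*$ arises from $\pq Q/D$ pairs $(q,\chi)$. Hence, by \eqref{hyp},
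$$\sum_{q,\chi}W(\chi)\pi(\chi^*)^{2s}\pq Q^2\delta^2D^{-1}\pq D^{-2\kappa}|\cE|,$$
the sum being restricted to $D<d\le2D$. By H\"older's inequality, these characters contribute $\pq D^{-2\kappa j/s}|\cE|$ to \eqref{parseval}. Since $D^{2j/s}\ge L/R$, a dyadic summation over $D$ completes the proof.
\end{proof}

\section{The proof of Lemma \ref{farey2}}

Put $Z=Q^2$ and $\tau=1/\omega-1$, so that $n=Z^{1+\tau}$ and $0\le\tau<0.145$. For $k\in K_2$, the quantities $L$ and $Y$ of Section 6 equal $Z^{\tau/k}$ and $Z^{1/k}$ up to bounded powers of $R$.

Decompose each $f_k$ into its parts $f_{k,S}$, and dissect $\fF$ dyadically according to their sizes. Values below $n^{-2}$ contribute negligibly. It then suffices to consider sets $S_k$ and a non-empty set $\cE\subseteq\fF$ on which
$$V_k\le|f_{k,S_k}|<2V_k\qquad(k\in K_2).$$
Define $c\ge0$, $s\ge0$ and $v_k$ by
$$|\cE|=|\fF|Z^{-c},\qquad R^{|S_4|}=Z^s,\qquad V_k=Z^{(\tau+1/2)/k+v_k}.$$
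The contribution of $\cE$ is $\pq G(0)^2Z^{1-\sigma_2+\Theta}$, where
$$\Theta=2(v_4+v_5+v_6+v_{10})-c.$$
In the rest of this section, we omit from inequalities between exponents an additive error that can be made arbitrarily small. Since $1-\sigma_2+0.0366+0.119<0.439$, the lemma will follow from
\begin{equation}\label{Theta}\Theta\le0.0366-0.119\tau.\end{equation}

We first use the biquadrate to check the hypothesis of Lemma \ref{gain}. Let $D_0=Q/P_4$, which equals $Z^{(1-\tau)/4}$ up to a bounded power of $R$. Let $d\mid q$ and $d\le D_0$, so that $q'=q/d\ge P_4$. By orthogonality, the sum of $|f_{4,S_4}(a/q)|^2$ over the residues $a$ in one class modulo $d$ is at most $q'$ times the number of solutions of
$$x^4\equiv x'^4\pmod{q'},$$
with $x,x'$ ranging as in $f_{4,S_4}$. There are $O(P_4Z^{-s})$ choices for $x$, and $O(1)$ choices for $b=(x',q)\le Z^s$. The number $x'/b$ is coprime to $q$ and at most $P_4Z^{-s}$. Its fourth power is determined modulo $q'/(q',b^4)\ge P_4Z^{-4s}$. So there are $\pq Z^{3s}$ choices for $x'$. Hence each class modulo $d$ contains $\pq q'P_4Z^{2s}V_4^{-2}$ elements of $\cE_q$, and we may take
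$$\delta=Z^{2s-2v_4-\tau/4}.$$

Put $y=c-4v_4+4s-\tau/2$. The conditions \eqref{hyp} hold for all $k\in K_2$ if $v_4\ge s$ and $y\le(1-2\kappa)(1-\tau)/4$. We therefore choose
$$\kappa=\begin{cases}0&\text{if }v_4\le s,\\ \frac12&\text{if }v_4>s\text{ and }y\le0,\\ \max\big(0,\frac12-\frac{2y}{1-\tau}\big)&\text{if }v_4>s\text{ and }y>0,\end{cases}$$
and put $\mu=\kappa\tau$. We use Lemma \ref{rescale} when $\kappa=0$ and Lemma \ref{gain} otherwise. With the pairs of Lemma \ref{table}, they give
\begin{align}
5.582\,v_4&\le c-\mu/4-3s/2,\label{c1}\\
6.773\,v_4&\le c+0.05195-\mu/4-3s/2,\label{c2}\\
7.298\,v_5&\le c+0.03898-\mu/5,\label{c3}\\
8.211\,v_6&\le c+0.0322-\mu/6,\label{c4}\\
13\,v_{10}&\le c+0.04263-\mu/10,\label{c5}
\end{align}
and also $11v_{10}\le c$.

Suppose that $v_4\le s$. Then \eqref{c1} gives $7.082\,v_4\le c$. Since
$$\frac2{7.082}+\frac2{7.298}+\frac2{8.211}+\frac2{11}<1,$$
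we deduce from \eqref{c3} and \eqref{c4} that $\Theta\le0.0186$. This implies \eqref{Theta}.

Suppose that $v_4>s$ and $y\le0$, so that $\mu=\tau/2$. Multiply \eqref{c1}--\eqref{c5} by the numbers $b/u$ of \eqref{weights} and add. This gives $\Theta\le0.03235-0.096\tau$, which again implies \eqref{Theta}.

Finally, suppose that $v_4>s$ and $y>0$. From \eqref{c3}--\eqref{c5},
$$2(v_5+v_6+v_{10})\le0.6715c+0.02509-0.1107\mu.$$
Adding $0.047$ times \eqref{c1} and $0.221$ times \eqref{c2}, we obtain
\begin{equation}\label{last}1.759v_4+2(v_5+v_6+v_{10})\le0.9395c+0.0366-0.1777\mu-0.402s.\end{equation}
As $2\tau/(1-\tau)<0.34$, we have
$$\mu\ge\tau/2-0.34y=0.67\tau-0.34c+1.36v_4-1.36s.$$
Hence $0.1777\mu\ge0.119\tau-0.0605c+0.241v_4-0.242s$. Inserting this in \eqref{last} gives \eqref{Theta}, and Lemma \ref{farey2} is proved. \qed

\section{The pruning argument}

Let $S_k(q,a)=\sum_{x=1}^qe(ax^k/q)$. For $(a,q)=1$ this is $O(q^{1-1/k})$, by \cite[Theorem 4.2]{V}. Put
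$$I_2(\beta)=\int w(t/\sqrt n)e(t^2\beta)dt,\qquad I_3(\beta)=\int_{X/4}^{X/2}e(t^3\beta)dt.$$
By \cite[Theorem 4.1]{V} and partial summation, for $k\in\{2,3\}$ and $(a,q)=1$,
\begin{equation}\label{approx}F_k(a/q+\beta)=q^{-1}S_k(q,a)I_k(\beta)+O\big(q^{1/2+\varepsilon}(1+n|\beta|)^{1/2}\big).\end{equation}

\begin{proof}[Proof of Lemma \ref{farey3}]
We have bounds of the form
$$\sum_{\alpha\in\fF}|(F_3F)(\alpha+\beta)|^2\pq F_3(0)^2F(0)^2n^{E_1},\qquad \sum_{\alpha\in\fF}|G(\alpha+\beta)|^2\pq G(0)^2n^{E_2}.$$
By \eqref{addsieve} and Lemma \ref{meanF}, we may always take $E_1=0.1721$. If $\omega\le\lambda$, then by \eqref{approx} and Lemma \ref{farey1} we may take
$$E_1=0.4468\omega+\max(-\omega/3,\ \omega/2-2/3).$$
The values of $E_2$ come from Lemmas \ref{farey1} and \ref{farey2}. We choose as follows.
$$\begin{array}{c|c|c|c}
\omega&E_1&E_2&E_1+E_2-\omega/2\\ \hline
{[0.05,\,0.8]}&0.1135\omega&0.3157\omega&<-0.003\\
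{[0.8,\,0.874]}&0.9468\omega-2/3&0.3157\omega&<-0.0002\\
{[0.874,\,0.886]}&0.9468\omega-2/3&0.439\omega-0.119&<-0.0008\\
{[0.886,\,1]}&0.1721&0.439\omega-0.119&<-0.0009
\end{array}$$
Since $Q^{1/2}=n^{\omega/4}$, Cauchy's inequality gives the lemma.
\end{proof}

For smaller denominators a pointwise bound is enough.

\begin{lemma}\label{pointwise}Let $4\le k\le12$, $q\le n^{1/40}$, $(a,q)=1$ and $|\beta|\le R/n$. Then
$$f_k(a/q+\beta)\ll P_kq^{\varepsilon-1/k}.$$
\end{lemma}

\begin{proof}
Consider the terms $x$ with $(x,q)=d$. There are $O(1)$ values of $d$. If $d^k\ge q$, the trivial bound $O(P_k/d)$ suffices.

Otherwise, divide the remaining prime factors into two nearly equal groups. Then $x=dyz$, where $y\le Y$ and $z\le Z$ are coprime to $q$, with $YZ\ll P_k/d$ and $Y,Z\ge q$. Expand $e(x^k\beta)$ in its power series. Since $|\beta|P_k^k\le1$, we need only bound sums
$$\sum_{y,z}b_yc_z\,e(a'y^kz^k/q'),$$
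where $|b_y|,|c_z|\le1$, $q'=q/(q,d^k)$ and $(a',q')=1$. Collect the terms according to $y^k$ and $z^k$ modulo $q'$. By Cauchy's inequality and orthogonality, such a sum is
$$\ll q^{\varepsilon}YZq'^{-1/2}\ll P_kd^{k/2-1}q^{\varepsilon-1/2}\le P_kq^{\varepsilon-1/k}.$$
\end{proof}

\section{Proof of Theorem \ref{main}}

Fix $\eta$ sufficiently small, and take the Farey dissection of order $\lfloor\sqrt n\rfloor$. On the arc about $a/q$ we have $\alpha=a/q+\beta$ with $|\beta|\le1/(q\sqrt n)$. By \eqref{approx}, $F_2(\alpha)$ differs there from
$$F_2^*(\alpha)=q^{-1}S_2(q,a)I_2(\beta)$$
by $O(n^{1/4+\varepsilon})$. By Lemmas \ref{meanG} and \ref{meanF}, replacing $F_2$ by $F_2^*$ changes $\mathcal N(n)$ by
$$\ll n^{1/4+\varepsilon}\|F_3F\|_2\|G\|_2\ll\mathcal F(0)n^{-1.005}.$$
Integration by parts gives, for every $B>0$,
\begin{equation}\label{decay}F_2^*(a/q+\beta)\ll_B F_2(0)q^{-1/2}(1+n|\beta|)^{-B}.\end{equation}
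So we may discard the points with $|\beta|>R/n$.

By \eqref{decay} and Lemma \ref{farey3}, the arcs with $q>n^{1/40}$ contribute $o(\mathcal F(0)n^{-1})$. For $q\le n^{1/40}$ we use \eqref{approx}, \eqref{decay} and Lemma \ref{pointwise}. As $\frac12+\cdots+\frac1{12}>2.1$, the integrand is
$$\ll\mathcal F(0)(\log n)^{C}q^{-2.1}(1+n|\beta|)^{-2},\qquad C=r_4+\cdots+r_{12}.$$
Hence the arcs with $Q_0<q\le n^{1/40}$, where $Q_0=(\log n)^{10C+10}$, also contribute $o(\mathcal F(0)n^{-1})$.

Let $q\le Q_0$ and $|\beta|\le R/n$, so that $|\beta|P_k^k\le1/R$. Write $S_k^*(q,a)$ for the sum of $e(ax^k/q)$ over reduced residues $x$. The Siegel--Walfisz theorem, applied to the first prime factor, shows that for every $B>0$
$$f_k(a/q+\beta)=f_k(0)\Big(\frac{S_k^*(q,a)}{\varphi(q)}+O_B\big((\log n)^{-B}\big)\Big).$$
We use \eqref{approx} for $F_3$, and complete the integral over $\beta$ by means of \eqref{decay}. The classical bound $S_k^*(q,a)\ll q^{1/2+\varepsilon}$ gives
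$$A(q):=\sum_{\substack{a=1\\(a,q)=1}}^q\frac{S_2(q,a)S_3(q,a)}{q^2}\prod_{k=4}^{12}\frac{S_k^*(q,a)}{\varphi(q)}\,e(-an/q)\ll q^{-4},$$
so the sum over $q$ may be completed too. We arrive at
$$\mathcal N(n)=F(0)G(0)\,\mathfrak S(n)\,\mathfrak J(n)+o(\mathcal F(0)n^{-1}),$$
where $\mathfrak S(n)=\sum_{q\ge1}A(q)$ and, by Fourier inversion,
$$\mathfrak J(n)=\int_{-\infty}^{\infty}I_2(\beta)I_3(\beta)e(-n\beta)d\beta=\int_{X/4}^{X/2}\frac{dt}{2\sqrt{n-t^3}}\asymp F_2(0)F_3(0)n^{-1}.$$

It remains to show that $\mathfrak S(n)\gg1$. This series is the product of the local densities $\sum_{h\ge0}A(p^h)=1+O(p^{-4})$. For every prime $p$ and every integer $m$, the congruence $x^2+y^3\equiv m\pmod p$ has a non-singular solution. For $p=2$ take $y=1$, and for $p=3$ take $x=1$. For $p\ge5$, take $(x,y)=(1,-1)$ if $p\mid m$. Otherwise the curve is smooth and has at least $p-2\sqrt p>0$ affine points. By Hensel's lemma, each local density is therefore at least $1/p$.

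Thus $\mathfrak S(n)\gg1$. This proves \eqref{goal}, and with it Theorem \ref{main}. \qed

\end{document}
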